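\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbb A}\newcommand{\W}{\mathbb W}\newcommand{\TT}{\mathbb T}
\newcommand{\pp}{\mathfrak p}\newcommand{\pb}{\overline{\mathfrak p}}
\newcommand{\PP}{\mathfrak P}\newcommand{\qq}{\mathfrak q}\newcommand{\cc}{\mathfrak c}
\newcommand{\fS}{\mathfrak S}\newcommand{\fX}{\mathfrak X}\newcommand{\fL}{\mathfrak L}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
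\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}
\newcommand{\sP}{\mathscr P}\newcommand{\bTh}{\boldsymbol\Theta}
\newcommand{\eps}{\varepsilon}\newcommand{\z}{\mathbf z}\newcommand{\bm}{\mathbf m}
\newcommand{\BDP}{\mathscr L^{\rm BDP}_{\pp}}
\DeclareMathOperator{\Char}{Char}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ann}{Ann}

\begin{document}
\title[The signed Heegner point main conjecture]{The signed Heegner point main conjecture for elliptic curves of arbitrary conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Castella and Wan formulated a supersingular analogue of Perrin-Riou's Heegner point main conjecture and proved it for certain semistable curves. We prove it in general: the conductor need not be square-free, nothing is assumed on the image or the ramification of the mod $p$ representation, and the curve may have complex multiplication. The new ingredient is a lower bound for Selmer groups, obtained from congruences with theta lifts to definite unitary groups of large rank.
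\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{The signed main conjecture}

Fix an elliptic curve $E/\Q$ of conductor $N$, a prime $p>3$ of good supersingular reduction, and an imaginary quadratic field $K$ whose discriminant $-D_K$ is prime to $N$. Factor $N=N^+N^-$ into its split and inert parts. Our only hypothesis is:
\begin{equation}\tag{H}\label{H}
\text{$p=\pp\pb$ splits in $K$, and $N^-$ is square-free with an even number of prime factors.}
\end{equation}
Let $K_\infty=\bigcup K_n$ be the anticyclotomic $\Z_p$-extension of $K$, and put $\Gamma=\Gal(K_\infty/K)$, $\Lambda=\Z_p[[\Gamma]]$ and $T=T_pE$.

At an ordinary prime, Perrin-Riou \cite{PR} predicted that the index of the $\Lambda$-adic Heegner class measures the torsion in the dual Selmer group. Castella and Wan \cite{CW} found the supersingular counterpart. Given a sign $\eps$, one imposes the $\eps$-condition of Kobayashi and B.-D.~Kim at both primes above $p$, and keeps the classical conditions elsewhere. This defines a compact Selmer group $\fS^\eps\subset H^1_{\rm Iw}(K_\infty,T)$, and a subgroup of $\Sel_{p^\infty}(E/K_\infty)$ whose Pontryagin dual we call $\fX^\eps$. Choose a parametrization $\pi_E:J_{N^+,N^-}\to E$ by the Jacobian of the Shimura curve $X_{N^+,N^-}$ which is surjective on $p$-adic Tate modules; one exists because $E[p]$ is irreducible. The Heegner points of $p$-power conductor then yield a class $\z^\eps\in\fS^\eps$ \cite[\S5.1]{CW}.

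\begin{conj}[Castella--Wan]\label{conj}
Assume \eqref{H}. For each sign $\eps$, the modules $\fS^\eps$ and $\fX^\eps$ have $\Lambda$-rank one, and
\[
\Char_\Lambda(\fX^\eps_{\rm tors})=\Char_\Lambda(\fS^\eps/\Lambda\z^\eps)^2 .
\]
\end{conj}

This is proved in \cite[Thm.~A]{CW} when $N$ is square-free, $N^-\neq1$, and $E[p]$ is ramified at all primes dividing $N^-$. Bertolini, Longo and Venerucci \cite{BLV} allow additive reduction. They require that the mod $p$ representation be surjective, that $p$ not divide the class number of $K$, that $E[p]$ be ramified and without local invariants at the primes dividing $N^+$, and that it be ramified at the primes $\ell\mid N^-$ with $\ell\equiv\pm1\pmod p$. The results of Burungale, B\"uy\"ukboduk and Lei \cite{BBL} also carry image and ramification hypotheses; see the introduction of \cite{LZ} for a recent summary.

\subsection{The main results}

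\begin{ThmA}
Conjecture~\ref{conj} is true. Moreover, both sides have $\mu$-invariant zero.
\end{ThmA}

\begin{rem}
In \cite[Conj.~1.2]{CW} the right-hand side is multiplied by $\delta_{N^+,N^-}/(c_E^2u_K^2)$, where the denominator is a $p$-adic unit and $\delta_{N^+,N^-}$ is a ratio of modular degrees. We have omitted this constant, as in \cite{LZ}, and Theorem~A shows that one must: the formula with the constant holds exactly when $\delta_{N^+,N^-}$ is a $p$-adic unit. This can fail when $E[p]$ is unramified at a prime dividing $N^-$; see \cite{RT}.
\end{rem}

Let $R_0=W(\overline{\mathbf F}_p)$ and let $\BDP(E)\in R_0[[\Gamma]]$ be the $p$-adic $L$-function of Bertolini, Darmon and Prasanna, as in \cite[Thm.~2.7]{CW}. Let $\fX_\pp(E)$ be the dual of the Selmer group over $K_\infty$ which is relaxed at $\pp$ and strict at $\pb$. We also obtain \cite[Conj.~5.8]{CW}.

\begin{ThmB}
Assume \eqref{H}. Then $\fX_\pp(E)$ is $\Lambda$-torsion, and $\BDP(E)^2$ generates its characteristic ideal in $R_0[[\Gamma]][1/p]$.
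\end{ThmB}

\subsection{Outline of the argument}

The Heegner point Kolyvagin system gives one divisibility, and the equidistribution of CM points shows that $p\nmid\z^\eps$ (Section~\ref{sec:heeg}). What remains is the inequality of $\lambda$-invariants
\[
2\lambda(\BDP(E))\le\lambda(\fX_\pp(E)).
\]
In the works above the lower bound comes ultimately from Eisenstein congruences, such as those of \cite{CLW}. We use theta series instead.

Over a real quadratic field $F$, the curve $E$ gives an automorphic form on a definite unitary group in two variables, whatever its conductor. We lift its anticyclotomic twists to a definite unitary group in $n$ variables. The lifts form a $\Lambda$-adic family, whose Petersson norm interpolates the values at $s=n/2$ of the twisted $L$-functions of $E/KF$. We take $n$ \emph{large but $p$-adically close to $2$}. Since $n$ is close to $2$, these values have the same $\lambda$-invariant as the central ones. Since $n$ is large, a Stone--Weierstrass argument for theta functions shows that the family vanishes nowhere (\S\ref{ss:nonvan}); no computation of Fourier--Jacobi coefficients is needed. The zeros of the $p$-adic $L$-function therefore force congruences (Theorem~\ref{thm:cong}), and these produce Selmer classes (Theorem~\ref{thm:gal}). We get the sum of the desired inequalities for $E$ and its twist by $F$, and the Kolyvagin system separates the two.

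Several ideas are borrowed. Bounding a Selmer group through the congruences of a theta family goes back to Hida and Tilouine \cite{HT}; see \cite{Klo,HP} for other lifts. Theta lifts also appear in the Selmer converse announced in \cite{OAI}, which we do not use. Combining a real quadratic base change with an Euler system is the strategy of \cite{BCS} at ordinary primes. Section~\ref{sec:gal} is Ribet's method in the form given to it by Bella\"iche and Chenevier \cite{BC}, and Section~\ref{sec:heeg} follows Cornut, Vatsal and Howard. We do not treat $p=3$, or $p$ inert in $K$.

\section{$p$-adic $L$-functions}

\subsection{Notation}

Fix an isomorphism $\C\simeq\C_p$ and an embedding $K\subset\C$ inducing $\pp$. Limits of sequences are $p$-adic. Reciprocity maps send uniformizers to geometric Frobenius elements, and $\chi$ is the cyclotomic character, of Hodge--Tate weight $1$. We often use that $G_{\Q_p}$ acts on $E[p]$ through the full normalizer of a non-split Cartan subgroup \cite[\S1.11]{Ser}, hence absolutely irreducibly.

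Choose a prime $D_F\equiv1\pmod{4pD_K}$ not dividing $N$. Put $F=\Q(\sqrt{D_F})$ and $L=KF$, so that $p$ splits completely in $L$. The twist $E'$ of $E$ by $F$ is supersingular at $p$ and satisfies \eqref{H}. Let $S\not\ni p$ be a finite set of primes containing the divisors of $2ND_KD_F$; it will be enlarged once, in \S\ref{ss:groups}. We also write $S$ for the places above $S$, and $G_{K,S}$, $G_{L,S}$ for the Galois groups with ramification allowed at $S$ and $p$.

Fix an unramified Hecke character $\psi$ of $K$, trivial on $\A_\Q^\times$, with $\psi_\infty(z)=(z/\bar z)^m$ and $m>0$. Replacing $\psi$ by a power, we may assume that $p-1$ divides $m$ and that the avatar $\hat\psi(y)=\psi(y_f)(y_\pp/y_{\pb})^m$ is a character $\Gamma\to1+p\Z_p$. Let $\Psi:G_K\to\Lambda^\times$ be the tautological character.

Elements of $\cB=R_0[[\Gamma]]\otimes_{R_0}\C_p$ are bounded analytic functions on the open disc of characters $x$ of $\Gamma$. For an integer $r\ge1$, we write $\cF(r)$ for the value of $\cF$ at $\hat\psi^r$. For sequences, $a_r\sim b_r$ means that $a_r=CA^ru_rb_r$ with $C,A\in\C_p^\times$ and $u_r\to1$.

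\begin{lem}\label{lem:asymp}
Let $\cF,\cG\in\cB$.
\begin{enumerate}
\item If $\cF(r)\to0$ as $r\to\infty$, then $\cF=0$.
\item If $\cF(r)-a_r\to0$ and $a_r\sim\cG(r)$, then $\ord_x\cF\ge\ord_x\cG$ for all $x$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), $\cF(r)=\lim_j\cF(r+p^j)=0$ for all $r$. In (2) we may assume $\cF\ne0$, so that $\cG\neq0$. As $\cF$ and $\cG$ are bounded, $\cF(r+1)\cG(r)-A\cF(r)\cG(r+1)\to0$. By (1), the divisor of $\cF/\cG$ is invariant under translation by $\hat\psi$. Every orbit is infinite and lies in a closed disc, so this divisor is zero.
\end{proof}

\subsection{Translates of the anticyclotomic line}

Let $\Gamma_K$ be the Galois group of the $\Z_p^2$-extension of $K$.

\begin{thm}[{\cite[Thm.~2.11, Cor.~2.12]{CW}}]\label{thm:Lp}
There is $L_\pp(E)\in R_0[[\Gamma_K]][1/p]$ whose value at an unramified Hecke character $\xi$ with $\xi_\infty(z)=z^{\ell_1}\bar z^{\ell_2}$, $\ell_1\le-1$, $\ell_2\ge1$, and with avatar factoring through $\Gamma_K$, is
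\[
\frac{(\ell_2-1)!\,\ell_2!}{\pi^{2\ell_2+1}}\Bigl(\frac{\Omega_p}{\Omega_K}\Bigr)^{2(\ell_2-\ell_1)}
\prod_{\alpha^2=-p}\Bigl(1-\frac{\alpha\xi(\pp)}p\Bigr)\Bigl(1-\frac1{\alpha\xi(\pb)}\Bigr)\cdot L(E/K,\xi,1),
\]
where $\Omega_p,\Omega_K$ are CM periods. Its image in $R_0[[\Gamma]][1/p]$ is $\BDP(E)^2$ times a unit.
\end{thm}

For a place $v\in S$ of $K$, let $\mathcal E_v\in\Z_p[[\Gamma_K]]$ interpolate $L_v(E/K,\xi,1)^{-1}$. Its image in $\Lambda$ is nonzero. Let $\lambda_S(E)$ be the sum of the $\lambda$-invariants of these images. For an integer $b\ge0$ define $\cL_b(E)\in R_0[[\Gamma]][1/p]$ by
\[
\cL_b(E)(x)=\Bigl(L_\pp(E)\prod_{v\in S}\mathcal E_v\Bigr)(x^{-1}\hat\psi^{-b}\chi^{mb}).
\]
At $x=\hat\psi^r$ we have $(\ell_1,\ell_2)=(-mr,mr+2mb)$, and the factor at $p$ tends to $1$ as $r\to\infty$. From now on we put
\[
n=2mb+2,\qquad k=mr-1 .
\]
Since $\psi$ and $\psi^{-1}$ are conjugate, we obtain
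\begin{equation}\label{eq:interp}
\cL_b(E)(r)\sim(k+n-1)!\,(k+n-2)!\;L^S(E/K,\psi^{r+b},n/2).
\end{equation}
As $b\to0$ in $\Z_p$, the coefficients of $\cL_b(E)$ tend uniformly to those of $\cL_0(E)$. So if $\BDP(E)\ne0$, then for $b$ divisible by a large power of $p$,
\begin{equation}\label{eq:an}
\lambda(\cL_b(E))=2\lambda(\BDP(E))+\lambda_S(E).
\end{equation}

\section{Selmer groups}

Let $T_b=T\otimes\Lambda$, with the Galois action twisted by $\Psi\hat\psi^b\chi^{-mb}$. For a $\Lambda$-module $Y$ put
\[
\Sel_b(E,Y)=\ker\bigl(H^1(G_{K,S},T_b\otimes_\Lambda Y)\to H^1(K_{\pb},T_b\otimes_\Lambda Y)\bigr),
\]
and let $X_b(E)=\Sel_b(E,\Lambda^\vee)^\vee$, where $\vee$ denotes the Pontryagin dual. Since $E(K_{\pb})[p]=0$, the functor $\Sel_b(E,-)$ is left exact. Hence
\begin{equation}\label{eq:rep}
\Sel_b(E,Y)=\Hom_\Lambda(X_b(E),Y)
\end{equation}
for finite $Y$. Taking inverse limits and inverting $p$, the same holds for $Y=\Lambda_\PP/\PP^j$, where $\PP\ne(p)$ has height one.

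\begin{lem}\label{lem:alg}
Suppose that $\fX_\pp(E)$ is torsion. If $b$ is divisible by a large power of $p$, then $X_b(E)$ is torsion and
$\lambda(X_b(E))\le\lambda(\fX_\pp(E))+\lambda_S(E)$.
\end{lem}

\begin{proof}
For $v\in S$, the dual of $H^1(K_v,T_0\otimes\Lambda^\vee)$ is torsion, with the same $\lambda$-invariant as the image of $\mathcal E_v$. For split $v$ this is the local computation of \cite[Prop.~2.4]{GV}. Any other $v$ splits completely in $K_\infty$, and both invariants vanish. This proves the case $b=0$.

Let $g$ generate $\Char X_0(E)$. Some $p^cg$ lies in the Fitting ideal of $X_0(E)$. If $p^j\mid b$, then $X_b(E)/p^j\simeq X_0(E)/p^j$ by \eqref{eq:rep}. So the Fitting ideal of $X_b(E)$ contains an element congruent to $p^cg$ modulo $p^j$. For $j>c+\mu(g)$ this element is nonzero, with $\lambda$-invariant $\lambda(g)$.
\end{proof}

\section{Theta lifts}

In this section a finite place of $F$ is called split or non-split according to its behaviour in $L$.

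\subsection{The unitary group in two variables}\label{ss:groups}

Let $\sigma$ be the cuspidal representation of $\mathrm{PGL}_2(\A_F)$ attached to $E/F$. Its base change $\sigma_L$ is cuspidal, because $T$ is absolutely irreducible over $L$. Thus $\sigma\not\simeq\sigma\otimes\eta$, where $\eta$ is the character of $L/F$.

\begin{lem}\label{lem:U2}
Let $W'$ be a totally definite Hermitian plane over $L$, and write $U(W')^{\rm ad}=PD^\times$ for a quaternion algebra $D/F$. Consider the sum of the automorphic representations of $U(W')$ which agree with $\sigma$ at almost all split places. It is zero unless $\sigma$ transfers to $D$. In that case it is isomorphic to the pull-back of the transfer, and it is multiplicity free.
\end{lem}

\begin{proof}
Such representations have trivial central character. The image of $U(W')(\A_F)$ in $PD^\times(\A_F)$ consists of the elements whose reduced norm is everywhere a local norm from $L$. By the norm theorems of Hasse and Hasse--Schilling, the forms on $U(W')$ with trivial central character are therefore the restrictions of forms on $PD^\times$ to the half of the automorphic quotient where $\eta\circ{\rm Nrd}=1$. A representation of $PD^\times$ agreeing with $\sigma$ at almost all split places has base change $\sigma_L$ by \cite{Ram}, so it is the transfer of $\sigma$ or of $\sigma\otimes\eta$. These two spaces have the same restriction, and restriction is injective on each because they are distinct. Finally, at each place we restrict to a subgroup of index at most two, so no multiplicities arise.
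\end{proof}

Take $D$ ramified exactly at the two real places. It corresponds to a plane $W=L^2$ with Hermitian form ${\rm diag}(1,\beta)$, where $\beta\in F$ is totally positive and may be taken prime to $p$. Put $H=U(W)$, and let $\pi$ be an irreducible summand of the space in Lemma~\ref{lem:U2}. It is trivial at infinity and unramified at $p$. By weak approximation there is $f\in\pi$, spherical at $p$, with $f(1)\ne0$. Enlarge $S$ so that $\beta$ is a unit outside $S$ and $f$ is fixed by the stabilizer $\cK_H^S\subset H(\A_f^S)$ of the lattice $\mathcal O_L^2$. Write $\pi_S$ for the $\cK^S_H$-invariants of $\pi$.

For $h\in H(\A_F)$ with $\det h=y/\bar y$, put $\nu(h)=\psi(N_{L/K}y)$. This automorphic character is trivial on the compact subgroups of $H(\A_f)$, and on $H_v$ for non-split $v$. On $H(\A_f^p)$ the powers $\nu^r$ are the specializations of the $\Lambda^\times$-valued character $\boldsymbol\nu(h)=\Psi(N_{L/K}y)$.

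\subsection{Hida theory}

Let $b\ge1$, so that $n\geq10$. Let $G$ be the unitary group of $L^n$ with its standard form. The two $K$-embeddings $L\to\C$ identify $G(F\otimes\C)$ with $\GL_n(\C)^2$. This group contains both $G_\infty=U(n)^2$ and $G(F\otimes\Q_p)=\GL_n(\Q_p)^2$. For a pair of matrices, let $\Det$ be the product of the two determinants, and $\Delta$ the product of the two upper left $2\times2$ minors. Put $\cK_p=\GL_n(\Z_p)^2$, and let $\mathsf P$ be the upper parabolic subgroup of type $(2,n-2)$ in both factors. The level $\cK\subset G(\A_f^p)$ will be a product, standard outside $S$, and so small that
\[
G(F)\backslash G(\A_f)/\cK=\coprod_ig_i\cK_p,\qquad g_i\in G(\A_f^p),\quad g_1=1,
\]
with trivial stabilizers.

The functions $u\mapsto\Det(u)\Delta(\xi u)^k$, for $\xi\in M_{2\times n}(\C)^2$, span an irreducible representation $\cV_k$ of $\GL_n(\C)^2$. By Weyl's formula,
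\begin{equation}\label{eq:dim}
\dim\cV_k\sim\Bigl(\frac{(k+n-1)!\,(k+n-2)!}{k!\,(k+1)!}\Bigr)^2 .
\end{equation}
Let $\cS_k$ be the space of functions $\phi$ on $G(F)\backslash G(\A_F)/\cK\cK_p$ such that, for each $g\in G(\A_f)$, the function $\phi(g,\cdot)$ on $G_\infty$ lies in $\cV_k$. These are the highest weight vectors of weight $(k+1,k+1,1,\dots,1)$ at both real places. We identify $\phi$ with the continuous function $g\mapsto\phi(g,g_p)$ on $G(F)\backslash G(\A_f)/\cK$, and write $\cS_k(\Z_p)$ for the lattice of $\Z_p$-valued ones.

Define $\kappa:\Z_p^\times\to\Lambda^\times$ by $\kappa(u)=u^{-1}\Psi({\rm rec}_\pp u)$, and extend it by zero to $\Z_p$. On units it specializes to $u^k$ at $r$. Let $\cC$ be the module of continuous functions $\bm:G(F)\backslash G(\A_f)/\cK\to\Lambda$ with
\[
\bm(gq)=\Det(q)\,\kappa(\Delta(q))\,\bm(g)\qquad(q\in\mathsf P(\Z_p)).
\]
Its specialization $\cC(r)$ contains $\cS_k(\Z_p)$ as a saturated submodule.

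For $w\mid\pp$ and $2\le j<n$, let $\mathrm T_{w,j}$ be $p^{j+2k}$ times the spherical Hecke operator at $w$ of ${\rm diag}(p1_j,1_{n-j})$. Choosing upper triangular coset representatives $y$ with diagonal entries in $\{1,p\}$, we find
\begin{equation}\label{eq:T}
\mathrm T_{w,j}\phi(g)=\sum_y\bigl(p^2/\Delta(y)\bigr)^k\phi(gy).
\end{equation}
The terms with $\Delta(y)=p^2$ define an operator $\mathrm U_{w,j}$ on $\cC$. Put $\mathrm T=\prod\mathrm T_{w,j}$ and $\mathrm U=\prod\mathrm U_{w,j}$, in some fixed order, and let $e_{\mathrm T}=\lim\mathrm T^{i!}$. The following is a case of Hida's control theorem \cite{Hid}.

\begin{prop}\label{prop:hida}
The limit $e=\lim\mathrm U^{i!}$ exists on $\cC$, and $M=e\cC$ is free of finite rank over $\Lambda$. On $\cS_k(\Z_p)$ we have $e\equiv e_{\mathrm T}\pmod{p^k}$. For large $r$, the map $e:e_{\mathrm T}\cS_k(\Z_p)\to M(r)$ is an isomorphism commuting with the Hecke operators away from $p$.
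\end{prop}

\begin{proof}
Let $\mathfrak m$ be the maximal ideal of $\Lambda$. An element of $\cC/\mathfrak m^i$ is invariant under a principal congruence subgroup of $\cK_p$, of level $p^t$ say. The Iwahori decomposition shows that $\mathrm U_{w,j}$ does not increase $t$. It also shows that $\mathrm U_{w,2}$ lowers the level at $w$ by one as long as $t$ exceeds a bound depending only on $i$, equal to $1$ for $i=1$. So $e$ exists, and $e\cC/\mathfrak m^i$ is a finite direct summand of a free $\Lambda/\mathfrak m^i$-module. Hence $M$ is free of finite rank.

The congruence follows from \eqref{eq:T}, and it shows that the last map is injective modulo $p$. An element of $M/\mathfrak m$ has level $p$. After division by $\Det$, its restriction to $g_i\cK_p$ is a homogeneous function on the $\mathbf F_p$-points of the cone over ${\rm Gr}(2,n)^2$, of degree $k$ modulo $p-1$. For large $k$ every such function is given by a form of degree $k$ in the Pl\"ucker--Segre coordinates. So the element lifts to $\cS_k(\Z_p)$, and the map is surjective.
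\end{proof}

We need the following consequence of \cite[Cor.~5.3]{Lab}, \cite{MW} and \cite[Thm.~3.2.3]{CH}; see also \cite[\S2]{Gue}.

\begin{thm}\label{thm:galrep}
Let $\Pi$ be an automorphic representation of $G$ meeting $\cS_k$. Outside $S$, its base change to $L$ is an isobaric sum of representations
\[
\mu_i[n_i]=\mu_i|\cdot|^{(n_i-1)/2}\boxplus\dots\boxplus\mu_i|\cdot|^{(1-n_i)/2},
\]
with $\mu_i$ unitary, cuspidal and conjugate self-dual. There is a corresponding semisimple representation $\rho_\Pi$ of $G_{L,S}$, a sum of twists of those attached to the $\mu_i$. It is crystalline above $p$ and satisfies $\rho_\Pi^c\simeq\rho_\Pi^\vee\chi^{3-n}$. At $w\notin S$ its Frobenius eigenvalues (crystalline if $w\mid p$) are $q_w^{(n-3)/2}$ times the Satake parameters. Its Hodge--Tate weights at $w\mid\pp$ are $k+2,k+1,0,-1,\dots,3-n$.
\end{thm}

Let $\TT\subset{\rm End}_\Lambda(M)$ be the $\Lambda$-algebra generated by the Hecke operators with eigenvalues $\tr\rho_\Pi({\rm Frob}_w)$, for $w\notin S$ prime to $p$ and split over $F$. These act semisimply on each $\cS_k$, so $\TT$ is reduced. By Chebotarev's theorem the traces of the $\rho_\Pi$ glue to a continuous pseudocharacter $\mathbf t:G_{L,S}\to\TT$.

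Let $\cC_\cB$ be defined like $\cC$ with values in $R_0[[\Gamma]]$, and then tensored with $\C_p$. Thus $e\cC_\cB=M_\cB:=M\otimes_\Lambda\cB$. We say that forms $\phi_r\in\cS_k$ \emph{approximate} $\bm\in\cC_\cB$ if $\bm(r)-\phi_r\to0$ uniformly. They then determine $\bm$, by Lemma~\ref{lem:asymp}. By Proposition~\ref{prop:hida}, the forms $e_{\mathrm T}\phi_r$ approximate $e\bm$, and every element of $M_\cB$ can be approximated.

\subsection{Theta measures}

In this subsection and the next, $n$ is any positive even integer. Let $\W=\Hom_L(L^n,W)=M_{2\times n}(L)$, with the action $(g,h)\xi=h\xi g^{-1}$ of $G\times H$, and let $\fL=M_{2\times n}(\mathcal O_L)$. Taking the trace from $L$ to $K$ of the natural form makes $\W$ a positive definite Hermitian space over $K$. Put $Q(\xi)=(\xi,\xi)$, and give $\W$ the symplectic form ${\rm Tr}_{K/\Q}((\xi,\xi')/\sqrt{-D_K})$. Then $\fL$ is self-dual outside $S$.

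Let $\varrho$ be the Heisenberg representation of $\W(\A)$ and $\theta$ its theta functional. Let $\omega$ be the Weil representation of $G\times H$ on the same space, with trivial splitting characters \cite{Kud}; this is allowed because both dimensions are even. When $L^n$ is split into two summands of even dimension, $\omega|_H$ and $\theta$ decompose as tensor products. We use the following standard models.
\begin{itemize}
\item At $v\notin S$ there is a spherical vector whose matrix coefficient for $\varrho$ is $\mathbf 1_{\fL_v}$. We insert it silently at every place not mentioned. We put $\omega_S=\bigotimes_{v\in S}\omega_v$.
\item At split $v$, $\omega_v$ is the natural unitary action on Schwartz functions on $M_{2\times n}(F_v)$.
\item At infinity we use the Fock model on polynomials $P$ on $\W_\infty=M_{2\times n}(\C)^2$. For the right sign of $\sqrt{-D_K}$, and with $\tau_0=i/(2\sqrt{D_K})\in K$,
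\[
\langle\varrho(\xi)P,1\rangle=P(\xi)e^{2\pi i\tau_0Q(\xi)},\qquad
\omega(g,h)P(\xi)=\Det(g)\Det(h)^{-n/2}P(h^{-1}\xi g).
\]
\end{itemize}
For smooth vectors $\varphi,\varphi'$ away from $p\infty$, Poisson summation gives
\begin{equation}\label{eq:poisson}
\theta(P\otimes\varphi)\,\overline{\theta(1\otimes\varphi')}=\sum_{\xi\in\W\cap\fL_p}\Phi(\xi)P(\xi)e^{2\pi i\tau_0Q(\xi)},\qquad\Phi(\xi)=\langle\varrho(\xi)\varphi,\varphi'\rangle .
\end{equation}
As $\varphi,\varphi'$ run through $\omega_S$, the $S$-components of the $\Phi$ span all Schwartz functions on $\W_S$. In particular $\theta(1\otimes\varphi')\ne0$ for some $\varphi'\in\omega_S$.

By a \emph{measure} we mean a $\C_p$-linear combination of $R_0$-valued measures on $M_{2\times n}(\Z_p)^2$.

\begin{lem}\label{lem:meas}
There are a constant $\varpi\in\C_p^\times$ and, for each $\varphi$, measures $\mu_\varphi$ and $\mu'_\varphi$ such that for all homogeneous $P$
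\[
\int P\,d\mu_\varphi=\varpi^{\deg P}\theta(P\otimes\varphi),\qquad
\int\bar P\,d\mu'_\varphi=\varpi^{\deg P}\,\overline{\theta(P\otimes\varphi)} .
\]
Here $\bar P$ is the polynomial with conjugate coefficients.
\end{lem}

\begin{proof}
The curve $\C/(\Z+\Z\tau_0)$ has CM by an order of $K$ of conductor prime to $p$, so it is ordinary at $p$. Let $\varpi$ be the ratio of its $p$-adic and complex periods. By the $q$-expansion principle for $p$-adic modular functions \cite[Ch.~V, VIII]{Katz}, if $g_j$ are modular forms of weights $k_j$ and level prime to $p$, and $\sum g_j$ has $q$-expansion over $R_0$, then $\sum\varpi^{k_j}g_j(\tau_0)\in R_0$.

Let $\Phi$ be the characteristic function of a coset of a lattice. A holomorphic polynomial is harmonic for $Q$. So $g_P=\sum\Phi(\xi)P(\xi)q^{Q(\xi)}$ is a modular form of weight $4n+\deg P$ and level prime to $p$. The $\xi$ which occur lie in $M_{2\times n}(\Z_p)^2$. Hence the linear form sending a homogeneous $P$ to $\varpi^{4n+\deg P}g_P(\tau_0)$ takes values in $R_0$ on all polynomials which are $\Z_p$-valued on $M_{2\times n}(\Z_p)^2$. By Mahler's theorem it is an $R_0$-valued measure $\mu^\Phi$. By linearity and \eqref{eq:poisson} we obtain $\mu_\varphi$. For $\mu'_\varphi$, conjugate \eqref{eq:poisson} and replace $\xi$ by $\bar\xi$.
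\end{proof}

\subsection{Non-vanishing}\label{ss:nonvan}

\begin{lem}\label{lem:unit}
For $n=2$ there are $\varphi_1,\varphi_1'\in\omega_S$ such that $\int\kappa(\Delta)\,d\mu_{\varphi_1}$ and $\int\kappa(\Delta)\,d\mu'_{\varphi_1'}$ are units of $\cB$.
\end{lem}

\begin{proof}
Take $t$ so large that $1_2$ is the only shortest vector of $1_2+2^t\fL$. The modular form
\[
g=\sum_{\xi\in1_2+2^t\fL}\Delta(\xi)^{m-1}q^{Q(\xi)}
\]
has leading coefficient $1$, so its reduction modulo $p$ has finitely many zeros. The CM points $4^j\tau_0$ have infinitely many distinct reductions, because ordinary reduction preserves their endomorphism rings. They have the same periods up to $p$-adic units. So the normalized value of $g$ at some $4^j\tau_0$ is a unit.

Let $\Phi$ be the characteristic function of $2^j(1_2+2^t\fL)$. Then $\int\Delta^{m-1}d\mu^\Phi\in R_0^\times$. This integral is congruent to $\int\kappa(\Delta)d\mu^\Phi$ modulo the maximal ideal of $R_0[[\Gamma]]$, so the latter is a unit. Since $2\in S$, we can write $\Phi$ as a sum of matrix coefficients of $\omega_S$. By \eqref{eq:poisson}, $\mu^\Phi=\mu_{\varphi_1}$ for some $\varphi_1\in\omega_S$. The conjugate formula shows likewise that $\mu^\Phi=\mu'_{\varphi'_1}$ for some $\varphi_1'$.
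\end{proof}

At a split place, call a Schwartz function \emph{regular} if both it and its Fourier transform are supported on matrices of rank $2$. Call $\varphi\in\omega_S$ regular if it is a sum of pure tensors which are regular at all split $v\in S$.

For $b\ge1$ and $\varphi$ in the representation $\omega_S$ attached to $L^{2mb}$, put
\[
\alpha_\varphi(h)=\nu(h)^b\,\theta(\omega(h)(1\otimes\varphi)).
\]
This function is $H_\infty$-invariant, so it is a locally constant function on the compact space $Y=H(F)\backslash H(\A_f)/\cK_H^S$. Let $\mathcal A_b$ be the space of all the $\alpha_\varphi$, and $\mathcal A_b^{\rm reg}$ the subspace given by regular $\varphi$. Both are stable under $H_S$. Taking tensor products shows that $\mathcal A_b\mathcal A_{b'}\subset\mathcal A_{b+b'}$ and $\mathcal A_b\mathcal A^{\rm reg}_{b'}\subset\mathcal A^{\rm reg}_{b+b'}$.

\begin{lem}\label{lem:SW}
Let $O\subset Y$ be the image of a compact open subgroup of $H_S$. Then $\mathbf 1_O\in\mathcal A_b^{\rm reg}$ for all multiples $b$ of some integer $b_0$.
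\end{lem}

\begin{proof}
First we find $\alpha\in\mathcal A_1^{\rm reg}$ with $\alpha(1)\ne0$. Take a pure tensor $\varphi$ with $\theta(1\otimes\varphi)\ne0$. For $\xi\in\W$ integral outside $S$,
\[
\theta(1\otimes\varrho(\xi_S)\varphi)=\theta(\varrho(-\xi_\infty)1\otimes\varphi),
\]
which is nonzero if $\xi_\infty$ is small. At a split place, $\varrho(\xi_v)$ translates the supports of $\varphi_v$ and of its Fourier transform by the two components of $\xi_v$. So $\varrho(\xi_v)\varphi_v$ is regular for $\xi_v$ in a non-empty open set. The set $S$ contains a non-split place, above $D_K$. Strong approximation away from that place provides a $\xi$ meeting all the conditions.

Next let $h\in Y$, $h\neq1$. We claim that some $\alpha\in\mathcal A_1$ vanishes at $h$ but not at $1$. Otherwise evaluation at $1$ and at $h$ are proportional. By \eqref{eq:poisson}, so are the positive Radon measures
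\[
\sum_{\xi\in\W\cap\fL^S}e^{2\pi i\tau_0Q(\xi)}\delta_\xi\qquad\text{and}\qquad
\sum_{\xi\in\W\cap h\fL^S}e^{2\pi i\tau_0Q(\xi)}\delta_{h_S^{-1}\xi}
\]
on $\W_S$, where $\fL^S=\prod_{v\notin S}\fL_v$. Comparing atoms, $h_S$ maps $\W\cap\fL^S$ onto $\W\cap h\fL^S$. Hence $h_S$ is the image of some $\gamma\in H(F)$, and $\gamma\fL^S=h\fL^S$. This means that $h=1$ in $Y$, and the claim follows.

As $Y\smallsetminus O$ is compact, a finite product of these functions gives some $\alpha\in\mathcal A^{\rm reg}_{b'}$ supported in $O$, with $\alpha(1)\ne0$. It takes finitely many values, so by the Vandermonde determinant $\int\alpha^j\ne0$ for some $j\ge1$. Averaging $\alpha^j$ over the compact open subgroup gives $\mathbf 1_O\in\mathcal A^{\rm reg}_{jb'}$. Now take powers.
\end{proof}

Apply Lemma~\ref{lem:SW} to a subgroup fixing $f$, $\varphi_1$ and $\varphi_1'$. \emph{From now on $b$ is a positive multiple of $b_0$, and $n=2mb+2$.} Choose a regular $\varphi_2$ with $\alpha_{\varphi_2}=\mathbf 1_O$. Using $L^n=L^2\oplus L^{2mb}$, we form the regular vectors
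\[
\varphi_0=\varphi_1\otimes\varphi_2,\qquad\varphi_0'=\varphi'_1\otimes\varphi_2,
\]
and we take the level $\cK$ small enough to fix both.

\subsection{The $\Lambda$-adic lift}

The group $H_\infty$ acts on $\Delta^k$ by $\Det^{-k-n/2}=\nu^{-r-b}$. For $\varphi\in\omega_S$ and $f_1\in\pi_S$, put
\[
\Theta_r(\varphi,f_1)(g)=\varpi^{4k}\int_{H(F)\backslash H(\A_F)}\theta\bigl(\omega(g,h)(\Delta^k\otimes\varphi)\bigr)f_1(h)\nu(h)^{r+b}\,dh .
\]
This form lies in $\cS_k$, for any level fixing $\varphi$. It belongs to the theta lift $\Theta_r$ of $\pi\otimes\nu^{r+b}$. By Howe duality (see \cite{GT} and its references), $\Theta_r$ is zero or irreducible. Its component at a non-split $v$ is the irreducible local lift $\theta(\pi_v)$, which does not depend on $r$. At split $v\notin S$, its Satake parameters are those of $\pi_v\otimes\nu^{r+b}$ together with those of the trivial representation of $\GL_{n-2}$ (cf.\ Lemma~\ref{lem:local}). So $\rho_{\Theta_r}$ is the specialization at $r$ of
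\[
\rho_0=T_b\oplus1\oplus\chi^{-1}\oplus\dots\oplus\chi^{3-n}.
\]
At $w\mid\pp$ the first two Satake parameters have valuation $-k-n/2$. Hence the eigenvalue of $\mathrm T_{w,j}$ has valuation
\[
j+2k+\tfrac12j(n-j)-(2k+n)-\tfrac12(j-2)(n-j)=0,
\]
and $e_{\mathrm T}$ is the identity on $\Theta_r\cap\cS_k$.

\begin{prop}\label{prop:theta}
The forms $\Theta_r(\varphi,f_1)$ approximate an element $\bTh(\varphi,f_1)$ of $M_\cB$. Moreover $\bTh(\varphi_0,f)(1)\in\cB^\times$.
\end{prop}

\begin{proof}
The integral is a finite sum over representatives $h\in H(\A_f^p)$, with weights $c_h$ independent of $r$. For $u\in\cK_p$ define
\[
\bTh(\varphi,f_1)(g_iu)=\sum_hc_hf_1(h)\boldsymbol\nu(h)\nu(h)^b\Det(u)\int\kappa(\Delta(\xi u))\,d\mu_{\omega(g_i,h)\varphi}(\xi).
\]
By Lemma~\ref{lem:meas}, $\Theta_r(\varphi,f_1)$ is given by the same formula with $\Delta(\xi u)^k$ as integrand. At $r$ the two integrands agree modulo $p^k$. So the forms approximate $\bTh(\varphi,f_1)$, which is fixed by $e$ because they are fixed by $e_{\mathrm T}$.

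Since $\Delta$ involves only the first two columns and $\alpha_{\varphi_2}=\mathbf 1_O$, we have
\begin{equation}\label{eq:value}
\Theta_r(\varphi_0,f)(1)={\rm vol}(O)f(1)\,\varpi^{4k}\theta(\Delta^k\otimes\varphi_1).
\end{equation}
Thus $\bTh(\varphi_0,f)(1)={\rm vol}(O)f(1)\int\kappa(\Delta)d\mu_{\varphi_1}$, which is a unit by Lemma~\ref{lem:unit}.
\end{proof}

In particular $\Theta_r\cap\cS_k\ne0$ for large $r$. By Lemma~\ref{lem:asymp}(1), $\bTh$ inherits the equivariance properties of the $\Theta_r$. For instance, $\TT$ acts on these lifts through a $\Lambda$-algebra map $\vartheta:\TT\to\Lambda$ with $\vartheta\circ\mathbf t=\tr\rho_0$.

Give $\cK\cK_pG_\infty$ volume one, and define
\[
\sP_r(\phi)=\varpi^{4k}\dim\cV_k\cdot\bigl\langle\phi,\ \varpi^{-4k}\Theta_r(\varphi_0',f)\bigr\rangle\qquad(\phi\in\cS_k),
\]
where $\langle\ ,\ \rangle$ is the Petersson product.

\begin{prop}\label{prop:pair}
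There is a $\cB$-linear map $\sP:\cC_\cB\to\cB$ with the following properties.
\begin{enumerate}
\item If the $\phi_r$ approximate $\bm$, then $\sP(\bm)(r)-\sP_r(\phi_r)\to0$.
\item $\sP(\bm_0)\in\cB^\times$ for some $\bm_0\in M$.
\item $\ord_x\sP(\bTh(\varphi,f_1))\ge\ord_x\bigl(\cL_b(E)\cL_b(E')\bigr)$ for all $x$, all $f_1$, and all $\cK$-fixed $\varphi$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\xi(u)$ be the transpose of the first two columns of $u$. For $\phi\in\cS_k$ we can write $\phi(g_i,u)=\Det(u)P_i(\xi(u))$, where $P_i$ is a polynomial with $P_i(a\xi)=\Det(a)^kP_i(\xi)$ for $a\in M_2(\C)^2$. Schur's orthogonality relations give
\[
\dim\cV_k\int_{G_\infty}P_i(\xi(u))\,\Delta(\xi\bar u)^k\,du=P_i(\xi).
\]
By Lemma~\ref{lem:meas} it follows that $\sP_r(\phi)=\sum_i\int P_i\,d\mu_i(r)$, where
\[
\mu_i=\sum_hc_h\overline{f(h)}\,\boldsymbol\nu(h)^{-1}\nu(h)^{-b}\mu'_{\omega(g_i,h)\varphi_0'} .
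\]
For $\bm\in\cC_\cB$ put $\bm_i(\xi(u))=\Det(u)^{-1}\bm(g_iu)$ for $u\in\cK_p$. Extend $\bm_i$ by zero to $M_{2\times n}(\Z_p)^2$, and set $\sP(\bm)=\sum_i\int\bm_i\,d\mu_i$. Any $\xi$ not of the form $\xi(u)$ equals $a\xi(u)$ with $a$ integral and $p\mid\Det a$. So $P_i(\xi)\equiv0\pmod{p^k}$ for such $\xi$ when $\phi$ is integral. This proves (1).

Let $\bm\in\cC$ be supported on $g_1\cK_p$, with $\bm(u)=\Det(u)\kappa(\Delta(u))$. It is approximated by the forms $\phi_r$ with $P_1=\Delta^k$ and $P_i=0$ for $i\neq1$. The form $\sP_r$ factors through the projection onto $\Theta_r$, so $\sP_r(e_{\mathrm T}\phi_r)=\sP_r(\phi_r)$. As in \eqref{eq:value}, this number is ${\rm vol}(O)\overline{f(1)}\int\Delta^kd\mu'_{\varphi_1'}$. By (1) and Lemma~\ref{lem:unit}, $\bm_0=e\bm$ satisfies (2).

For (3) we use the Rallis inner product formula in the convergent range $n>4$ \cite{Li}. It gives
\[
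\sP_r(\Theta_r(\varphi,f_1))=C\varpi^{8k}\dim\cV_k\cdot\langle\Delta^k,\Delta^k\rangle\cdot
L^S\bigl(\tfrac{n-1}2,\sigma_L\otimes(\psi^{r+b}\circ N_{L/K})\bigr)\cdot Z_r,
\]
where $C\ne0$ is independent of $r$ and
\[
Z_r=\int_{H_S}\langle\omega(h)\varphi,\varphi_0'\rangle\langle\pi(h)f_1,f\rangle\nu(h)^{r+b}\,dh .
\]
At the non-split places $\nu$ is trivial. At a split place the integrand has compact support. Indeed, the condition on the support of a regular function bounds $h$ in $M_2(F_v)$, and the condition on its Fourier transform bounds $h^{-1}$, or vice versa. So $Z_r=Z(r)$ for some $Z\in\cB$.

By Cayley's identity, $\langle\Delta^k,\Delta^k\rangle\sim(k!\,(k+1)!)^2$. The $L$-value is the product of $L^S(E/K,\psi^{r+b},n/2)$ and $L^S(E'/K,\psi^{r+b},n/2)$. With \eqref{eq:interp} and \eqref{eq:dim} we get
\[
\sP_r(\Theta_r(\varphi,f_1))\sim\bigl(\cL_b(E)\cL_b(E')Z\bigr)(r).
\]
Now (3) follows from (1) and Lemma~\ref{lem:asymp}(2).
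\end{proof}

\subsection{The congruence ideal}

We first show that the lifts fill up a direct summand of their Hecke eigenspace. This takes one local and one global lemma. We write $\times$ for normalized parabolic induction, and $1$ for the trivial representation of $\GL_{n-2}$.

\begin{lem}\label{lem:local}
Let $v$ be split and let $\tau$ be an unramified twist of $\pi_v$. Then $(\omega_v\otimes\tau)_{H_v}$ is a quotient of $\tau\times1$ or of $1\times\tau$. Suppose that some $\varphi\otimes y$ with $\varphi$ regular has nonzero image. Then the quotient map is an isomorphism, and all such images lie in the unique irreducible subrepresentation.
\end{lem}

\begin{proof}
Let $\omega'\subset\omega_v$ be the space of functions supported in rank $2$, and $\omega''$ the space of functions whose Fourier transform is. The matrices of rank $2$ form one orbit, so the coinvariants of $\omega'\otimes\tau$ and $\omega''\otimes\tau$ are $\tau\times1$ and $1\times\tau$, in some order.

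Filter $\omega_v/\omega'$ by the strata of rank $0$ and $1$. As representations of $H_v$, the first piece is $|\det|^{\pm n/2}$, and the second is induced from a Borel subgroup, with one factor of the torus acting by $|\cdot|^{\pm(n-1)/2}$. So every irreducible quotient has $|\cdot|^{\pm(n-1)/2}$ in its cuspidal support. The same holds for $\omega_v/\omega''$ with the opposite sign. As $\pi_v$ is tempered and $n>2$, the cuspidal support of $\tau^\vee$ cannot contain both characters. Hence one of the two induced representations, $I_1$ say, surjects onto the coinvariants. Call the other $I_2$.

The representation $1\times1$ of $\GL_{2n-4}$ is irreducible. By \cite[\S2]{LM}, the socle of $I_1$ is therefore irreducible, occurs only once in $I_1$, and is isomorphic to the cosocle of $I_2$. The regular vectors map into the image of $I_2$. If that image is nonzero, its preimage in $I_1$ has ${\rm soc}(I_1)$ as a quotient. The kernel of this quotient map does not contain ${\rm soc}(I_1)$, so it is zero. Thus the preimage is ${\rm soc}(I_1)$, and both assertions follow.
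\end{proof}

\begin{lem}\label{lem:global}
For each non-split $v\in S$ there is a finite set $\Xi_v$ of irreducible representations of $G_v$ with the following property. Let $r$ be large, and let $\Pi$ be an irreducible space of automorphic forms meeting $\cS_k$, with $\rho_\Pi\simeq\rho_{\Theta_r}$. Then $\Pi_v\in\Xi_v$. If $\Pi_v\simeq\theta(\pi_v)$ for all non-split $v\in S$, then $\Pi=\Theta_r$.
\end{lem}

\begin{proof}
The partial standard $L$-function of $\Pi$ is
\[
L^S\bigl(s,\sigma_L\otimes(\psi^{r+b}\circ N_{L/K})\bigr)\prod_{i=0}^{n-3}\zeta_L^S\bigl(s+\tfrac{n-3}2-i\bigr).
\]
Its rightmost pole is at $s=(n-1)/2$. We use the unitary case of the theorem of Kudla and Rallis (\cite[\S9]{Yam}, \cite[Thm.~10.1]{BMM}): if the rightmost pole of the partial $L$-function of a cuspidal representation in $n$ variables is at $(n+1-d)/2>1$, then its theta lift to some unitary group in $d$ variables is nonzero. So $\Pi$ has a nonzero lift to $U(W')$ for some plane $W'$.

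By \cite{KV}, the middle entries of the highest weight of $\Pi_\infty$ determine the signatures of $W'$. They are thus those of $W$. Hence $\Pi$ pairs non-trivially with the theta lift of an irreducible automorphic representation $\pi'$ of the anisotropic group $U(W')$, and $\Pi_v\simeq\theta(\pi'_v)$ for all $v$. Comparing Satake parameters, Lemma~\ref{lem:U2} applies to $\pi'\otimes\nu^{-r-b}$. So at non-split $v$, the representation $\pi'_v$ is a constituent of the pull-back of $\sigma_v$ or of its Jacquet--Langlands transfer. This gives $\Xi_v$.

Under the last hypothesis, $\Pi_v\simeq\theta(\pi_v)$ at every non-split place, since outside $S$ both are spherical with the same base change. By the conservation relation \cite{SZ}, a representation of $G_v$ cannot be a lift from both Hermitian planes. So $W'\simeq W$ locally, and therefore globally. By Howe duality $\pi'_v\simeq\pi_v$ at all non-split $v$. Lemma~\ref{lem:U2} now gives $\pi'=\pi\otimes\nu^{r+b}$. Thus $\Pi\simeq\Theta_r$, and no irreducible subspace isomorphic to $\Theta_r$ is orthogonal to $\Theta_r$. Hence $\Pi=\Theta_r$.
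\end{proof}

Let $\cc=\vartheta(\Ann_\TT(\ker\vartheta))\subset\Lambda$ be the congruence ideal. It is nonzero because $\TT$ is reduced.

\begin{thm}\label{thm:cong}
For all $c\in\cc$ and all characters $x$ of $\Gamma$, we have $\ord_xc\ge\ord_x\bigl(\cL_b(E)\cL_b(E')\bigr)$.
\end{thm}

\begin{proof}
Let $R$ be the completed local ring of the disc at $x$, and put $M_R=M\otimes_\Lambda R$. Let $M_R[\vartheta]$ be the submodule killed by $\ker\vartheta$. Choose an element $\mathfrak e$ of the Hecke algebra of level $\cK$ at the non-split places of $S$ which acts as the identity on the invariants of $\bigotimes\theta(\pi_v)$, and as zero on the other members of $\prod\Xi_v$. Put
\[
d=\prod_{v\in S\text{ split}}\dim(\pi_v\times1)^{\cK_v}\prod_{v\in S\text{ non-split}}\dim\theta(\pi_v)^{\cK_v}.
\]
The factors at split places do not change if we twist $\pi_v$ by an unramified character or reverse the order of induction.

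By Lemma~\ref{lem:global}, for large $r$ the operator $\mathfrak e$ maps the $\vartheta(r)$-eigenspace of $\cS_k$ into $\Theta_r\cap\cS_k$. This has dimension at most $d$ by Lemma~\ref{lem:local}. By Proposition~\ref{prop:hida}, the module $\mathfrak eM_R[\vartheta]$ has rank at most $d$. It contains the $R$-span $\mathcal N$ of the lifts $\bTh(\varphi,f_1)$ of level $\cK$.

Specializing $\bTh$ at $x$ gives a $G_S$-equivariant map from
\[
\bigotimes_{v\in S\text{ split}}(\omega_v\otimes\tau_v)_{H_v}\otimes\bigotimes_{v\in S\text{ non-split}}\theta(\pi_v),
\qquad\tau_v=\pi_v\otimes(x\circ\boldsymbol\nu)\nu^b,
\]
to functions on $G(F)\backslash G(\A_f)$. By Proposition~\ref{prop:theta}, it does not kill $\varphi_0\otimes f$. By Lemma~\ref{lem:local}, the $\cK$-invariants of the source therefore have dimension $d$, and $\varphi_0\otimes f$ lies in its unique irreducible subrepresentation. So the map is injective, and $\mathcal N$ contains $d$ elements which are independent modulo the maximal ideal of $R$. It follows that $\mathcal N=\mathfrak eM_R[\vartheta]$.

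Let $c=\vartheta(t)$ with $t\in\Ann(\ker\vartheta)$. Then $\mathfrak et\bm_0\in\mathfrak eM_R[\vartheta]=\mathcal N$. Each $\sP_r$ factors through the projection onto $\Theta_r$, so $\sP(\mathfrak et\bm_0)=c\,\sP(\bm_0)$. We conclude by parts (2) and (3) of Proposition~\ref{prop:pair}.
\end{proof}

\section{Galois representations}\label{sec:gal}

\subsection{Filtrations at $p$}

For a minimal prime $\qq$ of $\TT$, let $\rho_\qq$ be the semisimple representation with trace $\mathbf t$ over an algebraic closure of the fraction field of $\TT/\qq$. It can be defined over a finite extension of $\TT/\qq$ with one element inverted. The points of that ring above the $\hat\psi^r$ are Zariski dense. At all but finitely many of them, the constituents of $\rho_\qq$ remain irreducible and $\rho_\qq$ specializes to $\rho_\Pi$ for some $\Pi$ meeting $e_{\mathrm T}\cS_k$. We call these points \emph{classical}.

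\begin{lem}\label{lem:flag}
For $w\mid p$, the restriction of $\rho_\qq$ to $G_{L_w}$ has an increasing filtration with one graded piece of dimension two and $n-2$ of dimension one. Inertia acts on the latter by $1,\chi^{-1},\dots,\chi^{3-n}$, in this order. The piece of dimension two comes first if $w\mid\pp$, and last if $w\mid\pb$.
\end{lem}

\begin{proof}
Consider a classical point and $w\mid\pp$. The eigenvalue of $\mathrm T_{w,j}$ is a unit. So the $j$th symmetric function of the crystalline Frobenius eigenvalues has valuation $-2k+j(j-5)/2$, which is the height of the Hodge polygon at $j$. The Newton and Hodge polygons thus share their vertices at $j=2,\dots,n-1$, and weak admissibility gives the filtration of $\rho_\Pi$. The case $w\mid\pb$ follows by conjugate self-duality. Since flag varieties are proper, the filtration exists for $\rho_\qq$ as well.
\end{proof}

\subsection{Construction of Selmer classes}

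\begin{thm}\label{thm:gal}
For every height one prime $\PP\ne(p)$ of $\Lambda$,
\[
\len_\PP(\Lambda/\cc)\le\len_\PP\bigl(X_b(E)\oplus X_b(E')\bigr).
\]
\end{thm}

\begin{proof}
We may assume $\cc\subset\PP$. Let $R$ be the completion of $\Lambda_\PP$, with residue field $\Bbbk$. Let $A$ be the completed localization of $\TT/\Ann(\ker\vartheta)$ at $\vartheta^{-1}(\PP)$, and put $I=(\ker\vartheta)A$. Then $A$ is reduced, finite and flat over $R$, and $A/I=R/\cc$. Its minimal primes lie over minimal primes $\qq\ne\ker\vartheta$ of $\TT$.

The residual constituents $T_b\otimes\Bbbk,1,\dots,\chi^{3-n}$ of $\mathbf t$ are absolutely irreducible and distinct, even on $G_{L_w}$ for $w\mid p$. Put $\cR=A[G_{L,S}]/\ker\mathbf t$. By \cite[Thm.~1.4.4, Prop.~1.5.1]{BC}, $\cR$ is a generalized matrix algebra, finite and torsion-free over $A$. More precisely, it has orthogonal idempotents $e_*,e_0,\dots,e_{n-3}$ with sum $1$, attached to these constituents and unique up to conjugation, with $e_*\cR e_*=M_2(A)$ and $e_i\cR e_i=A$. Moreover $\rho_0$ induces a surjection
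\[
\cR\to M_2(R/\cc)\times(R/\cc)^{n-2}.
\]
Let $J$ be its kernel. The finite length $\cR$-modules below are continuous $\Q_p$-representations, because $\mathbf t$ is continuous.

For a given $w\mid p$, we may choose the idempotents inside the image $\cR_w$ of $A[G_{L_w}]$. Then $e_i$, which has rank one, is the identity on the graded piece of Lemma~\ref{lem:flag} with inertial character $\chi^{-i}$. Hence
\begin{equation}\label{eq:loc}
e_i\cR_we_0=0\quad(i\ge1,\ w\mid p),\qquad\qquad e_*\cR_we_0=0\quad(w\mid\pb).
\end{equation}
Put $\mathcal M=\cR e_0/I\cR e_0$, whose isomorphism class does not depend on the idempotents. Write $e_*\cR e_0=B^2$ for an $A$-module $B$. We have $\mathcal M/J\mathcal M=R/\cc$ and $e_0J\mathcal M=0$.

\emph{Step 1: $J\mathcal M/J^2\mathcal M\simeq T_b\otimes B/IB$.}
Suppose that $e_i(J\mathcal M/J^2\mathcal M)\neq0$ for some $i\ge1$. Then $\mathcal M$ has a quotient which is an extension of $\Bbbk$ by $\Bbbk(-i)$. It is non-split, being generated by $e_0$. It splits at all $w\mid p$ by \eqref{eq:loc}, and $H^1(L_v,\Q_p(-i))=0$ for $v\nmid p$. But the everywhere locally trivial classes in $H^1(G_{L,S},\Q_p(-i))$ are dual to a subspace of $H^2(G_{L,S},\Q_p(1+i))$, which vanishes by Soul\'e's theorem \cite{Sou}. This is a contradiction.

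So $e_*$ is the identity on $J\mathcal M/J^2\mathcal M$, and Nakayama's lemma gives $J\mathcal M=\cR e_*\mathcal M$. Since $e_*Je_*=M_2(I)$, we get $e_*J^2\mathcal M=0$, which proves the claim. Applying Nakayama's lemma to $I$, we also get
\begin{equation}\label{eq:gen}
(1-e_0)\cR e_0=(1-e_0)\cR e_*\cR e_0 .
\end{equation}

\emph{Step 2: $B$ is a faithful $A$-module.}
Otherwise $B$ vanishes at a minimal prime, lying over $\qq$ say. By \eqref{eq:gen}, the image of $e_0$ in $\rho_\qq$ is a Galois stable line. Its character is unramified above $p$, so it has finite order by class field theory. It is residually trivial and ${\rm char}\,\Bbbk=0$, so it is trivial. Note also that $\rho_\qq$ has a constituent of dimension at least two, because $e_*\cR e_*=M_2(A)$.

At a classical point, $\Pi$ thus has Satake parameters of absolute value $q_w^{-(n-3)/2}$. Those of the $\mu_i$ in Theorem~\ref{thm:galrep} have absolute value greater than $q_w^{-1/2}$, by the bound of Jacquet and Shalika. So some $n_i\ge n-2$. As $\rho_\Pi$ is not a sum of characters, the base change of $\Pi$ must be $\mu\boxplus\mu'[n-2]$, with $\mu$ cuspidal on $\GL_2$ and $\mu'$ a character. In view of the Hodge--Tate weights, it follows that
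\[
\rho_\qq=\rho'\otimes\Psi\hat\psi^b\chi^{-mb}\ \oplus\ 1\oplus\chi^{-1}\oplus\dots\oplus\chi^{3-n},
\]
where the classical specializations of $\rho'$ have Hodge--Tate weights $0,1$ at every $w\mid p$.

These specializations are attached to cuspidal representations of $\GL_2(\A_L)$ which have a fixed infinitesimal character and are unramified outside $S$. Wild inertia at $S$ acts on $\rho'$ through a finite quotient, so their conductors are bounded, by local--global compatibility \cite{CH}. There are only finitely many such representations, so one of them occurs at infinitely many points. Hence, for each $g\in G_{L,S}$, the element $\tr\rho'(g)-\tr(g|T)$ of $\TT/\qq$ is algebraic over $\Q_p$. It lies in the prime $\vartheta^{-1}(\PP)$, which does not contain $p$, so it is zero. Thus $\mathbf t\equiv\tr\rho_0\pmod\qq$. This forces $\qq=\ker\vartheta$, a contradiction.

\emph{Step 3.}
By Step 2, the Fitting ideal of $B$ over $A$ is zero. So $\len_R(B/IB)\ge\len_R(R/\cc)$. By Step 1 we have an extension
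\[
0\to T_b\otimes B/IB\to\mathcal M/J^2\mathcal M\to R/\cc\to0,
\]
which splits at all $w\mid\pb$ by \eqref{eq:loc}. Pushing it out gives a map
\[
\Hom_R(B/IB,R/\cc)\to\ker\Bigl(H^1(G_{L,S},T_b\otimes R/\cc)\to\prod_{w\mid\pb}H^1(L_w,T_b\otimes R/\cc)\Bigr).
\]
This map is injective. Indeed, $T_b\otimes\Bbbk$ has no invariants, so a nonzero element of the kernel would make $T_b\otimes\Bbbk$ a quotient of $\mathcal M$. That is impossible, since $e_0$ generates $\mathcal M$. By Shapiro's lemma and \eqref{eq:rep}, the target is $\Hom_\Lambda(X_b(E)\oplus X_b(E'),R/\cc)$. The source has the same length as $B/IB$, and the theorem follows.
\end{proof}

\section{Heegner points}\label{sec:heeg}

Let $y_n\in E(K_n)$ be the trace of the Heegner point of conductor $p^j$, where $j$ is minimal such that $K_n$ lies in the ring class field $K[p^j]$. Write $\mathbf T=T\otimes\Lambda(\Psi^{-1})$. We take the following from \cite{CW}; it is stated there without the hypotheses of their Theorem~A.

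\begin{thm}[Castella--Wan]\label{thm:CW}
\leavevmode
\begin{enumerate}
\item The module $H^1(K,\mathbf T)$ is $\Lambda$-free. For $n$ of the parity given by $\eps$, the Kummer class of $y_n$ is a $\Lambda$-multiple of the image of $\z^\eps$ \cite[\S5.1]{CW}.
\item The class $\z^\eps$ is the first term of a Kolyvagin system for $\mathbf T$ with the $\eps$-conditions above $p$ \cite[Thm.~5.13]{CW}.
\item An isomorphism $H^1_\eps(K_\pp,\mathbf T)\simeq\Lambda$ sends ${\rm loc}_\pp\z^\eps$ to $\BDP(E)$ times a unit of $R_0[[\Gamma]][1/p]$ \cite[Thm.~5.6]{CW}.
\item Suppose that ${\rm loc}_\pp\z^\eps\ne0$ and that $\fS^\eps$ has rank one. Then $\fX_\pp(E)$ is torsion, and for every height one prime $\PP\ne(p)$ \cite[Lem.~5.10, 5.11]{CW},
\[
2\ord_\PP\BDP(E)-\len_\PP\fX_\pp(E)=2\len_\PP(\fS^\eps/\Lambda\z^\eps)-\len_\PP\fX^\eps_{\rm tors}.
\]
\end{enumerate}
\end{thm}

\subsection{Indivisibility}

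The next result is due to Cornut \cite{Cor} and Vatsal \cite{Vat} under additional hypotheses. We follow their method.

\begin{prop}\label{prop:mu}
For all large $n$, we have $y_n\notin pE(K_n)$.
\end{prop}

\begin{proof}
Write $X=X_{N^+,N^-}$. Fix a prime $\ell\nmid NpD_K$ with $a_\ell(E)\not\equiv\ell+1\pmod p$. Up to a $p$-adic unit, the Heegner points are the images of CM points under $\jmath(x)=\pi_E((T_\ell-\ell-1)[x])$.

\emph{Step 1: there is a CM point $x\in X(K[c])$, for some $c$, with $\jmath(x)\notin pE(K[c])$.}
As $\pi_E$ is surjective on Tate modules, it is smooth over $\Z_p$ \cite[\S7.5, Thm.~4]{BLR}. So $\jmath$ is generically \'etale modulo $p$. The CM points of conductor prime to $p$ have infinitely many reductions, all ordinary. Choose one, $x_0$, whose reduction has no extra automorphisms and is a point where $\jmath$ is \'etale. In the Serre--Tate disc centred at $x_0$, the point $x_1$ with parameter $\zeta_p$ is again a CM point. Both are defined over a ring class field which embeds in the fraction field of $R_0[\zeta_p]$. The point $\jmath(x_1)-\jmath(x_0)$ lies in the formal group of $E$ over $R_0[\zeta_p]$, and its parameter is a uniformizer. Since $E(\overline{\mathbf F}_p)[p]=0$, it is not divisible by $p$. So we can take $x=x_0$ or $x=x_1$.

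\emph{Step 2: for some large prime $q$ inert in $K$, a reduction of $\jmath(x)$ is nonzero in $E(\mathbf F_{q^2})/p$.}
The image of $G_{K[c]}$ in ${\rm Aut}\,E[p]$ contains the norm one subgroup $C$ of a non-split Cartan subgroup. This group contains $-1$ and acts irreducibly. So the Kummer class of $\jmath(x)$ restricts to a surjective $G_{K[c]}$-equivariant homomorphism $s:G_{K[c](E[p])}\to E[p]$.

Suppose that $s((\tau h)^2)=0$ for all $h$ and all complex conjugations $\tau$. Then $s(\tau h\tau^{-1})=-s(h)$. Apply this to $\tau$ and to $\tau'=g\tau g^{-1}$ with $g\in G_{K[c]}$. We find that $\tau\tau'\in G_{K[c]}$ acts trivially on $E[p]$. So $\tau$ centralizes $C$, which is impossible for an element with eigenvalues $1$ and $-1$. Hence some $s((\tau h)^2)$ is nonzero, and we choose $q$ with Frobenius $\tau h$.

\emph{Step 3.}
Let $B$ be the definite quaternion algebra of discriminant $qN^-$. The supersingular points of $X$ modulo $q$ form the set $B^\times\backslash\hat B^\times/\hat{\mathcal O}^\times$, for an Eichler order $\mathcal O$ of level $N^+$. By Step 2, $\jmath$ induces a nonzero function $\phi$ from this set to $E(\mathbf F_{q^2})/p$, and $T_\ell\phi=a_\ell\phi$. A function with this eigenvalue is constant only if it is zero.

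Reduction of CM points is compatible with the action of $\hat K^\times$ by left multiplication \cite[\S3]{CV1}. Our points of conductor $p^j$ are represented by elements $g_j\in\hat B^\times$ with a common component $g$ away from $p$. For large $n$, the point $y_n$ is a trace over the torsion subgroup $G_0$ of $\Gal(K[p^\infty]/K)$. Let $G_1\subset G_0$ be the elementary $2$-group with basis the Frobenius elements at the primes $t\mid D_K$.

Summing over $G_1$ replaces $\phi$ by $\phi^*=\prod_{t\mid D_K}(1+w_t)\phi$. Here $w_t$ is right translation by $g_t^{-1}\varpi_tg_t$, for a uniformizer $\varpi_t$ of $K_t$. A function which is spherical at $t$ and killed by $1+w_t$ is invariant under two adjacent maximal compact subgroups, hence under ${\rm SL}_2(\Q_t)$. If it has Eichler level, it is then constant by strong approximation. So $\phi^*$ is nonzero, and therefore not constant.

Let $\Sigma$ be a set of representatives for $G_0/G_1$. By \cite[Cor.~2.10]{CV1} and \cite[\S2]{CV2}, for large $j$ the tuples $(\gamma\tau g_j)_{\tau\in\Sigma}$, with $\gamma\in\hat K^\times$, cover the $\Sigma$-fold power of the double coset space of any fixed Eichler level prime to $p$. So $\sum_{\tau\in\Sigma}\phi^*(\gamma\tau g_j)\ne0$ for some $\gamma$. This sum is the reduction of a conjugate of $y_n$.
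\end{proof}

By Theorem~\ref{thm:CW}(1), the class $\z^\eps$ is not divisible by $p$ in the free module $H^1(K,\mathbf T)$. Moreover ${\rm loc}_\pp\z^\eps\ne0$, since otherwise the $y_n$ of one parity would be torsion of order prime to $p$. Hence $\BDP(E)\neq0$.

\subsection{The Kolyvagin system bound}

\begin{prop}\label{prop:KS}
The modules $\fS^\eps$ and $\fX^\eps$ have rank one, and
\[
\Char_\Lambda(\fX^\eps_{\rm tors})\supset\Char_\Lambda(\fS^\eps/\Lambda\z^\eps)^2 .
\]
Both ideals have $\mu$-invariant zero.
\end{prop}

\begin{proof}
The last assertion follows from the others, because $p\nmid\z^\eps$. The others are \cite[Thm.~5.12]{CW}, where it is assumed that $G_K\to{\rm Aut}(T)$ is onto and that $E[p]$ is ramified at the primes dividing $N^-$. The proof there specializes the Kolyvagin system at height one primes $\mathfrak Q\ne(p)$ and applies \cite[Thm.~1.6.1]{How}. Under Howard's hypotheses (H.0)--(H.5), that theorem says that a Kolyvagin system with nonzero first term forces the Selmer group to have rank one, and bounds the length of the non-divisible part of the discrete Selmer group by twice the length of the quotient by that term. One then lets $\mathfrak Q$ approach a given height one prime, possibly $(p)$, as in \cite[Thm.~2.2.10]{How}. We check that neither assumption is needed.

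Surjectivity serves for (H.1), the absolute irreducibility of $E[p]$ over $K$; for the vanishing of $E[p]$ over ring class fields; and for (H.2), the vanishing of $H^1(K_\infty(E[p^\infty])/K,E[p])$. The first two follow from the image of $G_{K_\pp}$. For the third, take an element of this Galois group acting as $-1$ on $E[p]$. The limit of its $p^j$th powers is $-1$ on $T$ and trivial on $K_\infty$. It is thus central, and the cohomology vanishes. That irreducibility suffices here is also used in \cite{LZ}.

The ramification assumption concerns the places $v\mid N$. There the classical local conditions are all of $H^1(K_v,\mathbf T)$ for $\fS^\eps$, and zero for $\fX^\eps$. For all but finitely many $\mathfrak Q$, the group $H^1(K_v,\mathbf T/\mathfrak Q)$ is finite. So these conditions specialize to the Bloch--Kato conditions, which are cartesian and self-dual, as Howard requires.

The derivative class of conductor $c$ lifts to $\mathbf T$ over $K[c]$, and we claim that it lifts to $\mathbf T$ over $K_v$. If $v$ is inert, then it splits completely in $K[c]$. If $v$ is split, then $K_\infty$ is locally the unramified $\Z_p$-extension, and $K_\infty K[c]/K_\infty$ has local degree prime to $p$. Restriction is then injective on $H^2(K_v,\mathbf T)$, where the obstruction lies.

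Finally, the error term at $v$ in the control theorem is dual to $H^2(K_v,\mathbf T)[\mathfrak Q]$. For inert $v$, the module $H^2(K_v,\mathbf T)=H^2(K_v,T)\otimes\Lambda$ has no $\mathfrak Q$-torsion. For split $v$ it is finitely generated over $\Z_p$, so its $\mathfrak Q$-torsion has bounded order for all $\mathfrak Q$ outside its support. These bounds are uniform in $\mathfrak Q$, so the limit argument applies at every height one prime, including $(p)$.
\end{proof}

\section{Main results}

\subsection{The lower bound}

By Section~\ref{sec:heeg}, applied to $E$ and $E'$, both $p$-adic $L$-functions $\BDP$ are nonzero and both modules $\fX_\pp$ are torsion.

\begin{thm}\label{thm:lower}
$2\lambda(\BDP(E))+2\lambda(\BDP(E'))\le\lambda(\fX_\pp(E))+\lambda(\fX_\pp(E'))$.
\end{thm}

\begin{proof}
The set $S$ and the integer $b_0$ of \S\ref{ss:nonvan} do not depend on $b$. Take $b=b_0p^j$, with $j$ so large that \eqref{eq:an} and Lemma~\ref{lem:alg} hold for both curves. Counting zeros in Theorem~\ref{thm:cong}, and then applying Theorem~\ref{thm:gal}, we get
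\[
\lambda(\cL_b(E))+\lambda(\cL_b(E'))\le\lambda(\Lambda/\cc)\le\lambda(X_b(E))+\lambda(X_b(E')).
\]
Now apply \eqref{eq:an} and Lemma~\ref{lem:alg}, and cancel $\lambda_S(E)+\lambda_S(E')$.
\end{proof}

\subsection{Proof of Theorems A and B}

For a height one prime $\PP\ne(p)$, let $d_\PP(E)$ be the common value of the two sides in Theorem~\ref{thm:CW}(4). By Proposition~\ref{prop:KS}, we have $d_\PP(E)\ge0$ and $d_\PP(E')\ge0$. Theorem~\ref{thm:lower} says that
\[
\sum_{\PP\ne(p)}\deg(\PP)\bigl(d_\PP(E)+d_\PP(E')\bigr)\le0 .
\]
So $d_\PP(E)=0$ for every $\PP\neq(p)$. This is Theorem~B, and it is also the equality of Conjecture~\ref{conj} away from $(p)$. Proposition~\ref{prop:KS} gives the ranks, and shows that both sides are prime to $p$. This proves Theorem~A.\qed

\begin{thebibliography}{BMM}
\bibitem[BC]{BC} J.~Bella\"iche and G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
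\bibitem[BMM]{BMM} N.~Bergeron, J.~Millson and C.~M{\oe}glin, \emph{The Hodge conjecture and arithmetic quotients of complex balls}, Acta Math. 216 (2016).
\bibitem[BLV]{BLV} M.~Bertolini, M.~Longo and R.~Venerucci, \emph{The anticyclotomic main conjectures for elliptic curves}, arXiv:2306.17784.
\bibitem[BLR]{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.
\bibitem[BBL]{BBL} A.~Burungale, K.~B\"uy\"ukboduk and A.~Lei, \emph{Anticyclotomic Iwasawa theory of abelian varieties of $\GL_2$-type at non-ordinary primes II}, preprint.
\bibitem[BCS]{BCS} A.~Burungale, F.~Castella and C.~Skinner, \emph{Base change and Iwasawa main conjectures for $\GL_2$}, Int. Math. Res. Not. (2025).
\bibitem[CLW]{CLW} F.~Castella, Z.~Liu and X.~Wan, \emph{Iwasawa--Greenberg main conjecture for non-ordinary modular forms and Eisenstein congruences on ${\rm GU}(3,1)$}, Forum Math. Sigma 10 (2022).
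\bibitem[CW]{CW} F.~Castella and X.~Wan, \emph{Perrin-Riou's main conjecture for elliptic curves at supersingular primes}, Math. Ann. 389 (2024). Statements and numbering are those of arXiv:1607.02019.
\bibitem[CH]{CH} G.~Chenevier and M.~Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. 1 (2013).
\bibitem[Cor]{Cor} C.~Cornut, \emph{Mazur's conjecture on higher Heegner points}, Invent. Math. 148 (2002).
\bibitem[CV1]{CV1} C.~Cornut and V.~Vatsal, \emph{CM points and quaternion algebras}, Doc. Math. 10 (2005).
\bibitem[CV2]{CV2} C.~Cornut and V.~Vatsal, \emph{Nontriviality of Rankin--Selberg $L$-functions and CM points}, in $L$-functions and Galois representations, Cambridge Univ. Press, 2007.
\bibitem[GT]{GT} W.~T.~Gan and S.~Takeda, \emph{A proof of the Howe duality conjecture}, J. Amer. Math. Soc. 29 (2016).
\bibitem[GV]{GV} R.~Greenberg and V.~Vatsal, \emph{On the Iwasawa invariants of elliptic curves}, Invent. Math. 142 (2000).
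\bibitem[Gue]{Gue} L.~Guerberoff, \emph{Modularity lifting theorems for Galois representations of unitary type}, Compos. Math. 147 (2011).
\bibitem[Hid]{Hid} H.~Hida, \emph{Automorphic induction and Leopoldt type conjectures for $\GL(n)$}, Asian J. Math. 2 (1998).
\bibitem[HT]{HT} H.~Hida and J.~Tilouine, \emph{Anti-cyclotomic Katz $p$-adic $L$-functions and congruence modules}, Ann. Sci. \'Ec. Norm. Sup\'er. 26 (1993).
\bibitem[How]{How} B.~Howard, \emph{The Heegner point Kolyvagin system}, Compos. Math. 140 (2004).
\bibitem[HP]{HP} M.-L.~Hsieh and B.~Palvannan, \emph{On the congruence ideal associated to $p$-adic families of Yoshida lifts}, arXiv:2505.09975.
\bibitem[KV]{KV} M.~Kashiwara and M.~Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. 44 (1978).
\bibitem[Kat]{Katz} N.~Katz, \emph{$p$-adic interpolation of real analytic Eisenstein series}, Ann. of Math. 104 (1976).
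\bibitem[Klo]{Klo} K.~Klosin, \emph{Congruences among modular forms on ${\rm U}(2,2)$ and the Bloch--Kato conjecture}, Ann. Inst. Fourier 59 (2009).
\bibitem[Kud]{Kud} S.~Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. 87 (1994).
\bibitem[Lab]{Lab} J.-P.~Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, Int. Press, 2011.
\bibitem[LM]{LM} E.~Lapid and A.~M\'inguez, \emph{Geometric conditions for $\square$-irreducibility of certain representations of the general linear group over a non-archimedean local field}, Adv. Math. 339 (2018).
\bibitem[LZ]{LZ} A.~Lei and L.~Zhao, \emph{Kolyvagin's conjecture at non-ordinary primes}, arXiv:2609.13088.
\bibitem[Li]{Li} J.-S.~Li, \emph{Non-vanishing theorems for the cohomology of certain arithmetic quotients}, J. reine angew. Math. 428 (1992).
\bibitem[MW]{MW} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989).
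\bibitem[OAI]{OAI} OpenAI, \emph{The Selmer converse for elliptic curves at every prime}, preprint, 2026.
\bibitem[PR]{PR} B.~Perrin-Riou, \emph{Fonctions $L$ $p$-adiques, th\'eorie d'Iwasawa et points de Heegner}, Bull. Soc. Math. France 115 (1987).
\bibitem[Ram]{Ram} D.~Ramakrishnan, \emph{A refinement of the strong multiplicity one theorem for $\GL(2)$}, Invent. Math. 116 (1994).
\bibitem[RT]{RT} K.~Ribet and S.~Takahashi, \emph{Parametrizations of elliptic curves by Shimura curves and by classical modular curves}, Proc. Nat. Acad. Sci. USA 94 (1997).
\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972).
\bibitem[Sou]{Sou} C.~Soul\'e, \emph{$K$-th\'eorie des anneaux d'entiers de corps de nombres et cohomologie \'etale}, Invent. Math. 55 (1979).
\bibitem[SZ]{SZ} B.~Sun and C.-B.~Zhu, \emph{Conservation relations for local theta correspondence}, J. Amer. Math. Soc. 28 (2015).
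\bibitem[Vat]{Vat} V.~Vatsal, \emph{Special values of anticyclotomic $L$-functions}, Duke Math. J. 116 (2003).
\bibitem[Yam]{Yam} S.~Yamana, \emph{$L$-functions and theta correspondences}, Invent. Math. 196 (2014).
\end{thebibliography}
\end{document}
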